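\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\theta}{\vartheta}
\renewcommand{\S}{{\mathbb{S}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\D}{{\mathbb{D}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\moduli}{{\mathcal{M}}}
\newcommand{\annuli}{{\mathcal{A}}}
\newcommand{\abs}[1]{{\lvert #1\rvert}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\RealPart}{Re}
\DeclareMathOperator{\ImPart}{Im}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{WSconjecture}{Weinstein conjecture}

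\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}

\title[Legendrian open books and connected sums]{The Weinstein conjecture
for null-homologous Legendrian open books and for all non-trivial connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Niederkrüger and Rechtman showed that a Legendrian open book with non-zero
homology class forces a contractible closed Reeb orbit. We replace the homology
class by a finer invariant in the homology of a path space. It detects the
variation of the monodromy, and every sphere of infinite order in the homotopy
groups of the contact manifold. By studying holomorphic annuli between two
families of Legendrian open books, we also prove the Weinstein conjecture, in
every dimension, for every contact connected sum in which neither summand is a
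homotopy sphere.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

A contact form $\alpha$ for a contact manifold $(M,\xi)$ singles out a vector
field, its Reeb field $R_\alpha$, through the conditions
\begin{equation*}
  \iota_{R_\alpha}d\alpha = 0 \quad\text{ and }\quad \alpha(R_\alpha)=1 \;.
\end{equation*}

\begin{WSconjecture}
Every Reeb field on a closed manifold has a periodic orbit.
\end{WSconjecture}

In dimension three the conjecture is a theorem of Taubes \cite{Taubes}. Earlier,
Hofer \cite{Hofer} had found a \emph{contractible} orbit whenever $\xi$ is
overtwisted or $\pi_2(M)\ne0$. Albers and Hofer \cite{AH} carried the first of
these criteria to higher dimensions. For the second one, Niederkrüger and
Rechtman \cite{NR} replaced Hofer's $2$--sphere by an $(n+1)$--dimensional
submanifold $N\subset M^{2n+1}$ with a Legendrian open book. They obtained a
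contractible orbit if $[N]\ne0$ in $H_{n+1}(M;\Z_2)$.

Later work has concentrated on the belt spheres of subcritical surgeries.
Ghiggini, Niederkrüger and Wendl \cite{GNW} proved that it suffices for the belt
sphere to be non-zero in the oriented bordism of $M$. They could weaken this to
homotopical non-triviality if $\dim M=5$, or if $\dim M=7$ and the surgery has
index~$3$. Geiges and Zehmisch \cite{GZ} treated contact connected sums in which
neither summand is a homotopy sphere, assuming that the sum has non-trivial
fundamental group or torsion-free homology.

All these proofs run as follows. If there is no contractible orbit, the Bishop
disks extend to a compact moduli space $X$, and $X\times\D^2$ is a chain bounded
by the submanifold. We add two ideas. The first is to regard this chain as a
family of null-homotopies of loops. This gives a relation in a path space, where
the Hurewicz map loses much less information than in $M$. The second is to fill
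two parallel belt spheres at once. The pairs of intersecting disks bound a moduli
space of annuli, and this gives a quadratic relation between mapping degrees.

As a result, every contact form on $(M,\xi)$ has a contractible closed Reeb orbit
in each of the following cases, in any dimension:
\begin{itemize}
\item[(a)] $M$ contains a Legendrian open book whose monodromy has non-zero
  variation modulo~$2$, or acts non-trivially on the fundamental group of the page;
\item[(b)] $M$ contains a sphere $\S^m$ that carries a Legendrian open book or is
  a subcritical belt sphere, and whose order in $\pi_m(M)$ is infinite or
  divisible by a prime larger than $m$;
\item[(c)] $M$ is a contact connected sum, and neither summand is a homotopy sphere.
\end{itemize}
To our knowledge these criteria are new. Statement (c) removes the extra
hypotheses of \cite{GZ} altogether. Statement (b) leaves open the classes of
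finite order with only small prime factors, so it does not contain the results of
\cite{GNW} in dimensions $5$ and $7$.

Several ingredients come from earlier work. The Bishop family and the
intersection argument that isolates it are taken from \cite{Nie}, and the idea of
slicing a belt sphere into Legendrian open books from \cite{GNW}. The use of
degree-one evaluation maps goes back to \cite{McDuff}. Statement (a) is an
analogue of the theorem of Hu, Lalonde and Leclercq on Lagrangian monodromy
\cite{HLL}. The degeneration of an annulus into two disks is familiar in
Lagrangian Floer theory as the Cardy relation; compare \cite{BC,Abouzaid}.

\section{The main criteria}

Throughout, $(M,\xi)$ is a closed, connected, cooriented contact manifold of
dimension $2n+1\ge3$, and closed orbits may be multiply covered. We call $\xi$
\textbf{hypertight} if it has a contact form without contractible closed Reeb
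orbits. Whenever a conclusion of one of the theorems below fails, every contact
form for $\xi$ thus has such an orbit.

\begin{definition}[\cite{NR}]
A closed connected $(n+1)$--dimensional submanifold $N\subset M$ is a
\textbf{Legendrian open book} if it has an open book decomposition
$\theta\colon N\setminus B\to\S^1$ with Legendrian pages and with non-empty
binding $B=\{p\in N\mid T_pN\subset\xi_p\}$. We orient $\S^1$ so that contact
forms restrict on $N\setminus B$ to positive multiples of $d\theta$.
\end{definition}

Let $N\subset M$ be any closed connected submanifold with an open book
$(\theta,B)$, $B\neq\emptyset$. The closed page $P=\theta^{-1}(1)\cup B$ is
connected. Choose a flow $\Phi_\tau$ on $N$ that rotates the normal planes near
$B$ and satisfies $\theta\circ\Phi_\tau=e^{2\pi i\tau}\theta$. The monodromy
$\phi=\Phi_1|_P$ fixes $B$, and its classical \textbf{variation} is
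\begin{equation*}
  \var\colon H_*(P,B)\to H_*(P),\qquad [c]\mapsto[\phi_\#c-c]\;.
\end{equation*}

\begin{definition}
Let $\Omega_PM$ be the space of paths $[0,1]\to M$ with both ends on $P$. Define
$\sw,\ct\colon P\to\Omega_PM$ by $\sw(p)(\tau)=\Phi_\tau(p)$ and
$\ct(p)(\tau)=p$. The two maps agree on $B$, so we obtain a homomorphism
\begin{equation*}
  \Var\colon H_*(P,B)\to H_*(\Omega_PM),\qquad [c]\mapsto[\sw_\#c-\ct_\#c]\;,
\end{equation*}
which we call the \textbf{path variation} of $N$ in $M$.
\end{definition}

\begin{theorem}\label{thm:lob}
Let $N$ be a Legendrian open book in a hypertight contact manifold $(M,\xi)$.
Take homology with coefficients in $\Z_2$ or, if $N$ is spin, in $\Z$.
\begin{itemize}
\item[(i)] The path variation of $N$ vanishes.
\item[(ii)] The maps $H_*(N,P)\to H_*(M,P)$ and $\var$ vanish in every degree,
  and $\phi$ acts as the identity on $\pi_1(P,b)$ for $b\in B$.
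\item[(iii)] If $N$ is a homotopy sphere, then $P$ is contractible, and the class
  of $N$ lies in the kernel of the Hurewicz map
  $\pi_{n+1}(M)=\pi_n(\Omega M)\to H_n(\Omega M;\Z)$. This class has finite
  order, and no prime larger than $n+1$ divides the order.
\end{itemize}
\end{theorem}

\begin{remark}
Since $H_{n+1}(M)$ injects into $H_{n+1}(M,P)$, the first assertion of (ii) says
in degree $n+1$ that $[N]=0$. This special case is \cite[Theorem~1.(i)]{NR}.
Example~\ref{ex:whitehead} shows that the new criterion is strictly stronger.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:lob}]
We first set up the analysis. We include annuli and smooth finite-dimensional
families of Legendrian open books, because they will be needed for
Theorem~\ref{thm:belt}.

Fix a contact form $\alpha$ without contractible orbits. Given a second contact
form $\alpha_+=e^h\alpha$, put
\begin{equation*}
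  W=(-\infty,0]\times M,\qquad \lambda=e^t\alpha_+=e^s\alpha,\qquad s=t+h\;.
\end{equation*}
We identify $M$ with $\partial W$ and write $\pi\colon W\to M$ for the
projection. A $d\lambda$--compatible almost complex structure $J$ is
\emph{admissible} if it preserves $\xi$ along $\partial W$ and agrees on an end
$\{s\le s_0\}$ with an $s$--invariant structure $J_\alpha$ that preserves $\xi$
and sends $\partial_s$ to $R_\alpha$. Gradients are measured in a metric on $W$
that is $s$--invariant on the end.

The boundary $\partial W$ is strictly $J$--convex. The maximum principle and the
boundary point lemma therefore give:
\begin{itemize}
\item[($*$)] A non-constant connected holomorphic curve with boundary in
  $\partial W$ has no interior point on $\partial W$. It is transverse to
  $\partial W$, and its boundary is positively transverse to $\xi$.
\end{itemize}

By a \emph{disk} or an \emph{annulus} we mean a holomorphic map $u$ from $\D^2$
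or from $[0,L]\times\R/\Z$ to $W$ such that each boundary circle lies in the
totally real part $N\setminus B$ of a Legendrian open book and is mapped by
$\theta$ with degree one. By ($*$), $\theta\circ u$ is a diffeomorphism on each
boundary circle. Every disk thus has a unique \emph{normalized} parametrization,
meaning that $\theta(u(\zeta))=\zeta$ for $\zeta=1,i,-1$.

For a compact family of open books we also get a uniform bound
$\int_\partial u^*\lambda\le C$. By Stokes' theorem, the area
$\int u^*d\lambda$ is at most $C$. Likewise, the integral of
$u^*d(\chi(s)\alpha)$ over the part of $u$ in the end is at most $e^{-s_0}C$ for
every non-decreasing $\chi\colon\R\to[0,1]$. This bounds the Hofer energy and,
for $\chi\equiv1$, the $d\alpha$--energy.

\begin{proposition}\label{prop:compact}
Consider curves $u_\nu$ whose boundaries lie on Legendrian open books from a
compact family and stay a fixed distance away from the bindings.
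\begin{itemize}
\item[(a)] If the $u_\nu$ are normalized disks, a subsequence converges smoothly
  to a normalized disk.
\item[(b)] Let the $u_\nu$ be annuli of length $L_\nu$ whose two boundary circles
  are contractible in $M$ and stay a fixed distance apart. Then a subsequence
  either converges smoothly to an annulus, or has $L_\nu\to\infty$ and converges
  to two disks $v_\pm$ with $v_-(0)=v_+(0)$.
\end{itemize}
In the last case we use the coordinates $e^{-2\pi(\sigma+i\tau)}$ and
$e^{2\pi(\sigma-L_\nu+i\tau)}$ on the two halves of the annulus. The convergence
is uniform, and smooth away from the centers.
\end{proposition}

\begin{proof}
Reparametrized pieces of the $u_\nu$ with bounded gradient subconverge either in
$W$ or, after translation, in $(\R\times M,J_\alpha)$. We claim that every limit
plane or limit cylinder $v$ with bounded gradient is constant.

In $W$, the form $\lambda$ is bounded for the metric $d\lambda(\cdot,J\cdot)$.
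Since $v$ has finite area, the length--area inequality gives an exhaustion of the
domain by disks or finite cylinders whose boundary length in this metric tends to
zero. By Stokes' theorem $v$ has area zero.

In $\R\times M$, a non-constant plane of finite Hofer energy yields a contractible
closed Reeb orbit \cite[Theorem~31]{Hofer}, so planes are constant. Let $v$ be a
cylinder; its loops are contractible. If $v^*d\alpha\equiv0$, the lift of $v$ to
$\C$ has the form $(\RealPart F,\gamma(\ImPart F))$, where $\gamma$ is a Reeb
trajectory and $F$ is entire with bounded derivative. As $\RealPart F$ is
periodic, $F(\zeta)=T\zeta+\mathrm{const}$ with $T\in\R$. If $T\ne0$, then
$\gamma$ would be a contractible closed orbit, so $v$ is constant. A general $v$
has finite $d\alpha$--energy. Its translates towards either end therefore
subconverge to cylinders of the kind just treated, that is, to constants. Stokes'
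theorem now gives $v^*d\alpha\equiv0$, and the claim follows.

In case (b), let $\delta>0$ bound the distance between the boundary circles from
below, in the metric $d\lambda(\cdot,J\cdot)$. The Cauchy--Schwarz inequality
gives $L_\nu\ge\delta^2/C$.

Suppose that the gradient blows up along a sequence of points. Rescaling gives a
non-constant plane or half-plane with bounded gradient. By the claim it is a
half-plane $v$, so the points approach the boundary. There are radii
$r_j\to\infty$ for which the images of the half-circles have length tending to
zero, so the distance from $v(-r_j)$ to $v(r_j)$ tends to zero. By ($*$),
$\theta\circ v$ is strictly monotone on $\R$, and hence it makes a full turn.
Thus there are boundary arcs, shrinking to a point, on which the angle swept out
by $\theta\circ u_\nu$ tends to $2\pi$.

On a normalized disk, a short arc sweeps out at most $3\pi/2$. In case (a) the
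gradients are therefore bounded, the images stay in a compact set, and elliptic
regularity finishes the proof.

In case (b), a subsequence has at most one blow-up point on each boundary circle
and bounded gradient away from these points. Suppose that $L_\nu\to\infty$. By
the claim, for each $\epsilon>0$ there is an $R$ such that
$\abs{du_\nu}\le\epsilon$ on $[R,L_\nu-R]\times\R/\Z$ for large $\nu$. The
diameter of the image of this neck tends to zero with $\epsilon$. Indeed, suppose
it leaves the ball of a small radius $r>4\epsilon$ around $u_\nu(R,0)$, and cut
it off at the first loop that touches the boundary of the ball. On such balls,
$J$ is uniformly tamed by a constant multiple of $d\lambda$ with uniformly bounded
primitive. The piece therefore has area $O(\epsilon)$ by Stokes' theorem, and
area at least $\mathrm{const}\cdot r^2$ by the monotonicity lemma. Hence the two
limiting half-cylinders extend over the punctures with the same value
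$v_-(0)=v_+(0)$.

Finally, suppose that a boundary circle has a blow-up point. Then $\theta$ is
constant in the limit on the rest of this circle, and by ($*$) the adjacent limit
curve is a constant in $\partial W$. If $L_\nu\to\infty$, the other limit curve
touches $\partial W$ at its center and is the same constant. Whether or not
$L_\nu$ is bounded, this contradicts the separation of the two boundary circles.
\end{proof}

We turn to transversality. Consider a disk, an annulus or a pair of disks, and
assume that the boundary circles have disjoint images. By ($*$), every point
sufficiently close to the boundary is an injective point. Away from a finite set,
the number of branches having the same image as a given branch is locally
constant, as in the proof of \cite[Proposition~2.5.1]{MS}. So injective points
are dense.

Let $K\subset W$ be a compact set disjoint from the end. A connected curve as
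above that is not contained in $K$ has an injective point in the open set
$W\setminus(K\cup\partial W\cup\{s\le s_0\})$. By the Sard--Smale argument
\cite[Sections~3.2 and~3.4]{MS}, a generic perturbation of $J$ in this open set
makes the moduli spaces regular at all such curves. It also makes any given
condition on their values at marked points transverse. This includes the
condition $v_-(0)=v_+(0)$ on two regular disks with disjoint boundaries, unless
both lie in $K$.

\begin{definition}
A \textbf{disk filling} of an open book $(N,\theta,B)$ in $M$ is a compact space
$X$ of continuous maps $u\colon\D^2\to W$ with the following properties. It is a
topological manifold of dimension $\dim N-1$. Its boundary consists of the
constant maps to the points of $B$. Every other $u\in X$ maps $\S^1$ into
$N\setminus B$, and $\theta\circ u|_{\S^1}$ is an orientation preserving
homeomorphism fixing~$1$.
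\end{definition}

We use the following result of \cite[Section~3]{Nie}; see also the proof of
\cite[Theorem~1]{NR}. For a Legendrian open book one can choose $\alpha_+$, a
compact neighborhood $K$ of $B$ in $W$, and $J$ on $K$, so that $P\cap K$ is a
collar of $B$ that parametrizes a family of \emph{Bishop disks} $u_p$ with
$u_p(1)=p$. These are constant for $p\in B$, and otherwise normalized, regular
and of Maslov index~$2$. Every normalized disk that lies in $K$ or meets its
interior is one of the $u_p$.

Extend $J$ to a generic admissible structure. Let $X$ consist of all normalized
disks of Maslov index~$2$, together with the constant maps to $B$. The former
make up a manifold of dimension $(n+1)+2-3=n$. By the result just quoted and
Proposition~\ref{prop:compact}.(a), $X$ is a disk filling. If $N$ is spin, the
spin structure orients the determinant lines of the linearized operators
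\cite[Section~8.1]{FOOO}, and $X$ is orientable. The rest of the proof uses only
the existence of a disk filling, orientable when the coefficients are $\Z$.

\textbf{(i)} Define $f\colon(X,B)\to(P,B)$ by $f(u)=u(1)$. This map is the
identity on $B$. Let $X_0$ be a component of $X$ with non-empty boundary, and
write $f_*[X_0]=d\,[P]$. Taking boundaries shows that $d=\pm1$ and
$\partial X_0=B$. The formula $f_*(f^*a\cap[X_0])=\pm\, a\cap[P]$ and Lefschetz
duality imply that $f_*\colon H_*(X_0,B)\to H_*(P,B)$ is onto. It is therefore
enough to prove that
\begin{equation}\label{eq:homotopy}
  \sw\circ f\simeq\ct\circ f\colon X\to\Omega_PM\qquad\text{relative to }B\;.
\end{equation}

For $u\in X\setminus B$ let $\gamma_u(\tau)=u(e^{2\pi i\tau})$. Write
$\theta(\gamma_u(\tau))=e^{2\pi i a_u(\tau)}$, where $a_u$ increases from $0$
to~$1$. Then $p_u(\tau)=\Phi_{-a_u(\tau)}(\gamma_u(\tau))$ is a path in $P$
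starting at $f(u)$. For $r\in[0,1]$, the paths
\begin{equation*}
  \tau\mapsto\Phi_{(1-r)\tau+r a_u(\tau)}\bigl(p_u(r\tau)\bigr)
\end{equation*}
have both ends on $P$, and they deform $\sw(f(u))$ into $\gamma_u$. The loops
\begin{equation*}
  \tau\mapsto\pi\circ u\bigl(r+(1-r)e^{2\pi i\tau}\bigr)
\end{equation*}
then deform $\gamma_u$ into $\ct(f(u))$. When $u$ tends to $b\in B$, all these
paths tend uniformly to the constant path at $b$. This proves
\eqref{eq:homotopy}.

\textbf{(ii)} The flow $\Phi$ gives a relative homeomorphism from
$\bigl(P\times[0,1],\partial(P\times[0,1])\bigr)$ to $(N,P)$, and so an
isomorphism $H_j(P,B)\cong H_{j+1}(N,P)$. Its composition with
$H_{j+1}(N,P)\to H_{j+1}(M,P)$ equals $\Var$ followed by the map induced by
evaluation,
\begin{equation}\label{eq:evaluation}
  \Omega_PM\times\bigl([0,1],\{0,1\}\bigr)\to(M,P)\;.
\end{equation}
Hence it vanishes. The end point map $\Omega_PM\to P$ takes $\Var$ to $\var$, so
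$\var=0$.

The end point map also turns \eqref{eq:homotopy} into a homotopy
$\phi\circ f\simeq f$ relative to $B$. It remains to see that
$f_*\colon\pi_1(X_0,b)\to\pi_1(P,b)$ is onto. Lift $f|_{X_0}$ to a map $\tilde f$
into the connected cover $\widetilde P$ given by the image of $f_*$. The class
$\tilde f_*[X_0]\in H_n(\widetilde P,\partial\widetilde P;\Z_2)$ has non-zero
boundary $[\tilde f(B)]$. So $\widetilde P$ is compact and
$\partial\widetilde P=\tilde f(B)$, which means that the cover has one sheet.

\textbf{(iii)} A homotopy sphere is spin, so we use integer coefficients. Under
the isomorphism above, the boundary map $H_{j+1}(N,P)\to H_j(P)$ is $\pm\var=0$.
Thus $H_*(P)$ injects into $H_*(N)$, and $P$ is acyclic. If $n=1$, then $P$ is an
interval. If $n\ge2$, then $B$ is connected by duality. By van Kampen's theorem,
$\pi_1(N)$ is then the quotient of $\pi_1(P,b)$ by the relations $\phi_*g=g$.
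These relations are trivial by (ii), so $P$ is simply connected and hence
contractible.

The inclusions $\Omega M\subset\Omega_PM$ and $\Omega N\subset\Omega_PN$ are
therefore weak equivalences. The path variation of $N$ in itself sends $[P]$ to a
class in $H_n(\Omega N)\cong\Z$. This class is a generator, because
\eqref{eq:evaluation} takes it to a generator of $H_{n+1}(N,P)\cong\Z$. So it is
the Hurewicz image of a generator of $\pi_n(\Omega N)$. By naturality, the
Hurewicz image of $[N]\in\pi_n(\Omega M)$ is $\pm\Var[P]=0$. The statement about
the order is Lemma~\ref{lem:hurewicz} below.
\end{proof}

The finiteness in the next lemma is the theorem of Cartan and Serre; see
\cite[Appendix]{MM}. The bound on the primes comes from a routine weight
argument, for which we claim no originality.

\begin{lemma}\label{lem:hurewicz}
Let $G$ be the identity component of a loop space, and let $m\ge1$. Every element
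of the kernel of $\pi_m(G)\to H_m(G;\Z)$ has finite order, and no prime larger
than $m+1$ divides this order.
\end{lemma}

\begin{proof}
Fix an integer $\ell$. The power map $\psi(g)=g^\ell$ acts on $\pi_*(G)$ as
multiplication by $\ell$. Say that an abelian group with an endomorphism $\psi$
has \emph{weights in $[a,b]$} if each element is killed by a power of
$\prod_{j=a}^b(\psi-\ell^j)$. This property passes to invariant subgroups,
quotients, extensions and direct limits. Weights add under $\otimes$ and
$\mathrm{Tor}$, as one sees by filtering until $\psi$ acts by scalars.

Let $(\mathrm W_i)$ be the following property of a connected space with a
self-map: for $q\ge1$ the group $H_q$ has weights in $[1,q]$, and for $q>i$ it
has weights in $[2,q]$.

The space $K(A,i)$, with multiplication by $\ell$, satisfies $(\mathrm W_i)$ for
every abelian group $A$. For $i=1$ and $A$ cyclic, the reduced homology lies in
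the degrees $2j-1$, where the action is by $\ell^j$. The Künneth formula and
direct limits give the case $i=1$ in general. For $i\ge2$, the Serre spectral
sequence of the path fibration filters $H_q(K(A,i))$ by subquotients of
\begin{equation*}
  H_{q-r}\bigl(K(A,i);H_{r-1}(K(A,i-1))\bigr),\qquad 2\le r\le q\;.
\end{equation*}
By induction on $i$ and $q$, the terms with $r<q$ have weights in $[2,q]$. The
term with $r=q$ is covered by $(\mathrm W_{i-1})$.

Let $G_i$ be the Postnikov sections of $G$. The Serre spectral sequences of
$K(\pi_iG,i)\to G_i\to G_{i-1}$ have untwisted coefficients, and they show
inductively that $G_i$ satisfies $(\mathrm W_i)$. The relative Hurewicz theorem
gives a $\psi$--equivariant exact sequence
\begin{equation*}
  H_{m+1}(G_{m-1})\to\pi_m(G)\to H_m(G)\;.
\end{equation*}
Each element of the kernel is therefore killed by a power of the integer
$\prod_{j=2}^{m+1}(\ell-\ell^j)$. For $\ell=2$ this integer is non-zero. If
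$\ell$ is a primitive root modulo a prime $p>m+1$, it is prime to $p$.
\end{proof}

We now pass from a single Legendrian open book to the families that sweep out a
belt sphere.

\begin{definition}
Suppose that $(M,\xi)$ is obtained from a contact manifold, possibly
disconnected, by attaching a Weinstein handle \cite{Weinstein} of index $k$ with
$1\le k\le n$. The boundary $S\cong\S^{2n+1-k}$ of the cocore is called a
\textbf{subcritical belt sphere}. A $1$--handle joining two components produces
their \textbf{contact connected sum}.
\end{definition}

\begin{theorem}\label{thm:belt}
Let $(M,\xi)$ be a hypertight contact manifold.
\begin{itemize}
\item[(i)] Every subcritical belt sphere of dimension $m$ has finite order in
  $\pi_m(M)$, and no prime larger than $m$ divides this order.
\item[(ii)] If $(M,\xi)$ is the contact connected sum of $(M_1,\xi_1)$ and
  $(M_2,\xi_2)$, then $M_1$ or $M_2$ is a homotopy sphere.
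\end{itemize}
\end{theorem}

\begin{remark}
Spherical summands do occur in (ii), since every contact manifold is its own
connected sum with the standard sphere. Part (ii) cannot be deduced from a
statement about the homotopy class of the belt sphere; see
Example~\ref{ex:coprime}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:belt}]
We begin with a model for a neighborhood of the belt sphere $S$. It is a smooth
variant of the one in \cite{GNW}. Use coordinates $(w,z)\in\C^n\times\C$ with
$w=x+iy$, split $x=(x',x'')$ and $y=(y',y'')$ according to
$\R^k\times\R^{n-k}$, and put $\theta=z/\abs z$. Choose a smooth, proper, convex
function $\beta(x'')\ge0$ that vanishes exactly for $\abs{x''}\le3$. The
hypersurface
\begin{equation*}
  Y=\bigl\{\beta(x'')+\abs y^2+\abs z^2=1\bigr\}\cong\R^k\times\S^{2n+1-k}
\end{equation*}
is strictly pseudoconvex, and we give it the contact structure formed by its
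complex tangencies.

\begin{lemma}\label{lem:model}
For every $A>0$ there is a contact embedding of $Y\cap\{\abs{x'}\le A\}$ into $M$
under which the spheres $\{x'=\mathrm{const}\}$ are isotopic to $S$.
\end{lemma}

\begin{proof}
The forms
\begin{equation*}
  \lambda_r=-y'\,dx'-r\,d(x'\cdot y')+\tfrac12(x''\,dy''-y''\,dx'')
  +\tfrac12\abs z^2d\theta,\qquad r\in[0,1]\;,
\end{equation*}
restrict to contact forms on $Y_0=\{\abs{x''}^2+\abs y^2+\abs z^2=1\}$. By the
construction of the handle, a neighborhood of $S$ is contactomorphic to a
neighborhood of $\{x'=0\}$ in $(Y_0,\ker\lambda_1)$. The Moser vector field
$(x'\cdot y')R_{\lambda_r}$ vanishes on this sphere, so we may replace
$\lambda_1$ by $\lambda_0$.

The map $(x',y')\mapsto(\delta x',y'/\delta)$ preserves $\lambda_0$, and the
Liouville flow of $\lambda_0$ preserves $x'$. Projecting along this flow gives a
contactomorphism of $Y_0$ that multiplies $x'$ by $\delta$. Hence every compact
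subset of $Y_0$ embeds in the given neighborhood of $S$.

After rescaling $x'$, the structure $\ker\lambda_0$ consists of the complex
tangencies of $Y_0$. Interpolating linearly between $\abs{x''}^2$ and $\beta$
joins $Y_0$ to $Y$ through strictly pseudoconvex hypersurfaces that are invariant
under translations in $x'$. Gray's theorem on their closed quotients by $\Z^k$
completes the proof.
\end{proof}

Let $\rho\ge0$ be the function on $\C^{n+1}$ that is independent of $x'$,
homogeneous of degree one, and equal to $1$ on $Y$. It is convex with strictly
pseudoconvex level sets, so $\rho^2$ is strictly plurisubharmonic on
$\{\rho>0\}$. The Liouville field of $-d(\rho^2)\circ i$ is invariant under
dilations and under translations in $x'$, which together act cocompactly on
$\{\rho>0\}$. Its flow is therefore complete, and it identifies $\{0<\rho\le1\}$
with the negative half of the symplectization of $Y$.

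Put $q_\pm=(\pm3,0,\dots,0)\in\R^k$. Choose $\epsilon>0$ so small that
$\abs{x''}^2+\abs y^2+\abs z^2<1/4$ on $\{\rho\le\epsilon\}$, and let
\begin{equation*}
  S_\pm=Y\cap\{x'=q_\pm\},\qquad
  K_\pm=\bigl\{\abs{x'-q_\pm}\le2,\ \epsilon\le\rho\le1\bigr\},\qquad
  K=K_-\sqcup K_+\;.
\end{equation*}
Apply Lemma~\ref{lem:model} with $A$ large, and choose $\alpha_+$ to extend the
contact form induced by $-d(\rho^2)\circ i$. Then $K$ becomes a subset of $W$. We
take a generic admissible $J$ that equals $i$ on $K$.

For $c=(q_\pm,c'')\in\R^n$ let $N_c=Y\cap\{x=c\}\subset S_\pm$. If
$\abs{c''}\le3$, then $N_c=\{\abs y^2+\abs z^2=1\}$, and the contact form
restricts to a positive multiple of $\abs z^2d\theta$. So these $N_c$ are
Legendrian open books. Off the bindings, their tangent bundles are framed by the
coordinates $(y,\theta)$. These framings orient all the moduli spaces below.

To control the curves near the bindings and near the edge of the family, set
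\begin{equation*}
  G_c=-\sum_{j=1}^n(w_j-c_j)^2,\qquad\text{so that}\quad
  \RealPart G_c=\abs y^2-\abs{x-c}^2\;.
\end{equation*}
The function $G_c$ is real on $N_c$. Let $a_c=1/2$ if $\abs{c''}<2$ and $a_c=-1$
otherwise, and define
\begin{equation*}
  V_c=\{\rho\le1,\ \RealPart G_c>a_c\},\qquad
  \overline V_c=\{\rho\le1,\ \RealPart G_c\ge a_c\}\;.
\end{equation*}
On $\overline V_c$ we have $\abs{x-c}^2\le2$, and either $\abs y^2\ge1/2$ or
$\abs{x''}\ge2-\sqrt2>1/2$. Hence $\overline V_c$ is a compact subset of the
interior of $K_\pm$ in $W$.

\begin{lemma}\label{lem:barrier}
Let $u\colon\Sigma\to W$ be a compact connected holomorphic curve with non-empty
boundary, and suppose that each boundary point is mapped into $N_c$ or outside
$V_c$. If $u$ meets $V_c$, then it lies in $V_c$ and $w\circ u$ is constant.
\end{lemma}

\begin{proof}
On the open set $O=u^{-1}(V_c)$, the function $g=G_c\circ u$ is a proper
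holomorphic map to the half-plane $\{\RealPart>a_c\}$. It is bounded, and it is
real on $O\cap\partial\Sigma$. Over each of the two open quadrants cut out by the
real axis, $g$ is both open and proper. It would thus cover the whole quadrant if
it met it, which boundedness forbids. So $g$ is real, and therefore locally
constant. By properness the components of $O$ are compact, whence $O=\Sigma$. Now
$x\circ u$ is harmonic with constant boundary value $c$, so $w\circ u$ is constant.
\end{proof}

\textbf{(i)} Fix one of the two signs. The function $\theta$ defines an open book
on $S_\pm$ whose closed page is homeomorphic to the convex body
\begin{equation*}
  Q=\bigl\{w\in\C^n\bigm| x'=q_\pm,\ \beta(x'')+\abs y^2\le1\bigr\}
\end{equation*}
of dimension $2n-k$. The subset $Q_0\subset Q$ on which $\abs y^2>1/2$ or
$\abs{x''}>2$ is an open neighborhood of $\partial Q$. For $w$ in the closure of
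$Q_0$, the \emph{flat} map
\begin{equation*}
  u_w(\zeta)=\Bigl(w,\sqrt{1-\beta(x'')-\abs y^2}\;\zeta\Bigr),\qquad\zeta\in\D^2\;,
\end{equation*}
takes values in $K_\pm$.

Let $\moduli_\pm$ be the space of normalized disks of Maslov index $2$ with
boundary on one of the $N_c\subset S_\pm$, $\abs{c''}<3$. A normalized disk
contained in $K$ is flat, because $x\circ u$ is harmonic and $z\circ u$ has
degree one. It is also regular, because its linearized boundary problem is an
extension of $n$ line bundle problems of Maslov index $0$ by one of Maslov
index~$2$. So $\moduli_\pm$ is an oriented manifold of dimension $2n-k$. We put
\begin{equation*}
  X_\pm=\moduli_\pm\cup\{u_w\mid w\in Q_0\}\;.
\end{equation*}

By Lemma~\ref{lem:barrier}, a disk in $\moduli_\pm$ is one of the $u_w$,
$w\in Q_0$, as soon as $\abs{c''}>2$ or its boundary meets $\{\abs y^2>1/2\}$.
Hence $Q_0$ is an open subset of $X_\pm$, and its complement is compact by
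Proposition~\ref{prop:compact}.(a). The closure of $Q_0$ also parametrizes
elements of $X_\pm$, so $X_\pm$ is a compact manifold with boundary $\partial Q$.
The orientation of $\moduli_\pm$ extends to $X_\pm$, since radial projection shows
that $\moduli_\pm\cap Q_0\subset Q_0$ is a homotopy equivalence.

Thus $X_\pm$ is an oriented disk filling of $S_\pm$. The proofs of
Theorem~\ref{thm:lob}.(i) and (iii) apply to it, with $m$ in place of $n+1$, and
give the assertion.

\textbf{(ii)} Now $k=1$. The spheres $S_\pm$ cut $M$ into the open neck
$U=Y\cap\{\abs{x'}<3\}$ and two compact pieces $M_\pm$ with
$\partial M_\pm=S_\pm$. The quotients $M_\pm/S_\pm$ are homeomorphic to the two
summands. Consider the oriented $(2n+1)$--manifolds $F_\pm=X_\pm\times\D^2$ and
their evaluation maps
\begin{equation*}
  e_\pm\colon(F_\pm,\partial F_\pm)\to(W,S_\pm),\qquad(u,\zeta)\mapsto u(\zeta)\;.
\end{equation*}
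The restriction $\partial F_\pm\to S_\pm$ has degree $1$ or $-1$, since it is a
homeomorphism over $\{\abs y^2>1/2,\ z\ne0\}$. Let $d_\pm$ be the degree of
$\pi\circ e_\pm$ over $U$. Then $\pi\circ e_-$ has degree $d_-$ over $M_+$, and
its degree over $M_-$ differs from $d_-$ by one. The same holds with the signs
exchanged.

The following observation is, in a slightly different form, the basis of
\cite{GZ} and of the results on connected sums in \cite{GNW}. If one of the maps
$\pi\circ e_\pm$ has degree $d$ over $M_-$ or $M_+$, collapsing the rest of $M$
gives a map of degree $d$ from the double suspension
\begin{equation*}
  F_\pm/\partial F_\pm=(X_\pm/\partial X_\pm)\wedge\S^2
\end{equation*}
to the corresponding summand. Cup products vanish in a suspension. By Poincaré
duality, the summand is therefore a homology sphere over every field in which
$d\ne0$. If $\abs d=1$, it is also simply connected, because the map lifts to the
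universal cover. In that case it is a homotopy sphere.

It thus suffices to prove that
\begin{equation}\label{eq:quadratic}
  d_-\,d_+=0\;.
\end{equation}
Assume the contrary. Then both summands are rational homology spheres, and
$c_1(\xi)$ is a torsion class. Comparison with a flat disk shows that every disk
with boundary on one of the Legendrian open books $N_c$ has Maslov index~$2$, and
that every annulus with boundary on two of them has Maslov index~$4$.

\emph{Pairs of disks.} We identify an interior point $(u,\zeta)$ of $F_\pm$ with
the map $v=u\circ\mu$, where $\mu$ is the automorphism of $\D^2$ with $\mu(1)=1$
and $\mu(0)=\zeta$. Then $e_\pm(v)=v(0)$. The fiber product of $e_-$ and $e_+$ is
compact. It contains no boundary point of either factor by ($*$), and it involves
no flat map $u_w$, $w\in Q_0$, by Lemma~\ref{lem:barrier}. Disks contained in
$K_-$ and in $K_+$ cannot meet. For our generic $J$ the fiber product
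\begin{equation*}
  Z=\bigl\{(v_-,v_+)\in F_-\times F_+\bigm| v_-(0)=v_+(0)\bigr\}
\end{equation*}
is therefore a closed oriented manifold of dimension $2n$. Define
\begin{equation*}
  \Gamma\colon Z\times[-1,1]\to M,\qquad
  \Gamma(v_-,v_+,r)=
  \begin{cases}\pi(v_-(-r))&\text{if }r\le0\;,\\ \pi(v_+(r))&\text{if }r\ge0\;.\end{cases}
\end{equation*}
It maps the boundary into $S_-\cup S_+$, so it has a degree $\deg\Gamma$ over
$U$. We compute this degree in two ways.

\emph{Annuli show that $\deg\Gamma=0$.} Let $\annuli$ be the space of pairs
$(L,u)$, where $L>0$ and $u\colon[0,L]\times\R/\Z\to W$ is an annulus such that
\begin{equation*}
  u(0,\cdot)\subset N_{c_-}\subset S_-,\qquad
  u(L,\cdot)\subset N_{c_+}\subset S_+,\qquad
  \theta(u(0,0))=\theta(u(L,0))=1
\end{equation*}
for some $c_\pm$ with $\abs{c_\pm''}<3$. The Fredholm index for fixed $L$ and
$c_\pm$ is $4$. So $\annuli$ is an oriented manifold of dimension
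\begin{equation*}
  4+2(n-1)+1-2=2n+1\;.
\end{equation*}
No such annulus is contained in $K$. By Lemma~\ref{lem:barrier} it therefore
misses $V_{c_\pm}$, which implies that $\abs{c_\pm''}<2$ and that
$\abs z^2\ge1/2$ along its boundary. Its boundary circles lie on disjoint spheres
and are contractible. Proposition~\ref{prop:compact}.(b) shows that
$\annuli\cap\{L\le L_0\}$ is compact for every $L_0$, and that every sequence
with $L\to\infty$ subconverges to an element of $Z$.

We now use the gluing theorem for an interior node; see \cite[Chapter~10]{MS},
and \cite[Section~6]{Liu} for curves with boundary. It states that near a
compact, transversely cut out family of nodal curves, the smooth curves with a
fixed small gluing parameter are regular and form a manifold diffeomorphic to
that family. They converge uniformly to the corresponding nodal curves as the
parameter tends to zero. The pregluing changes the curves only near the node, so
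totally real boundary conditions are handled in the same way as Lagrangian ones.
Because the matching condition is complex linear, the diffeomorphism respects the
orientations given by the boundary framings, up to one overall sign
\cite[Theorem~4.3.1(a)]{WW}.

Our gluing parameter is $e^{-2\pi L}$. For large $L_0$, the space
$\annuli\cap\{L\le L_0\}$ is thus a compact oriented manifold with boundary
$\pm Z$. It carries the family of paths $\sigma\mapsto\pi(u(\sigma,0))$ from
$S_-$ to $S_+$. Over the boundary these paths are, after reparametrization,
uniformly close to those given by $\Gamma$. Hence $\Gamma$ is null-bordant as a
map to $(M,S_-\cup S_+)$, and $\deg\Gamma=0$.

\emph{A direct count shows that $\deg\Gamma=\pm d_-d_+$.} Choose a point
$p\in U\setminus\Gamma(Z\times\{0\})$ that is a regular value of $\pi\circ e_\pm$
and of both halves of $\Gamma$. Let $v_i^\pm\in F_\pm$ be the preimages of $p$,
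with local degrees $\epsilon_i^\pm$, and write $v_i^\pm(0)=(t_i^\pm,p)$. Then
$\sum_i\epsilon_i^\pm=d_\pm$, and $t_i^-\ne t_j^+$ for all $i$ and $j$.

Let $(v_-,v_+,-r)$, with $0<r<1$, be a preimage of $p$ under $\Gamma$.
Precomposition with $\mu_r(\zeta)=(\zeta+r)/(1+r\zeta)$ is an orientation
preserving diffeomorphism of the interior of $F_-$, and $v_-\circ\mu_r$ is one of
the $v_i^-$. The condition defining $Z$ becomes $v_i^-(-r)=v_+(0)$. So the first
half of $\Gamma$ contributes
\begin{equation*}
  \sum_i\epsilon_i^-\,\bigl(v_i^-|_{[-1,0]}\bullet e_+\bigr)
\end{equation*}
to the degree, where $\bullet$ is the intersection number in $W$, up to a sign
that depends only on the orientation conventions.

The arc $v_i^-|_{[-1,0]}$ joins $(t_i^-,p)$ to $S_-$ within $W\setminus S_+$. Its
intersection number with $e_+$ depends only on its end points, because any loop
in $W\setminus S_+$ can be pushed down in the $t$--direction until it misses
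$e_+(F_+)$. We may therefore replace the arc by the segment
$[t_i^-,0]\times\{p\}$, followed by a path in $U\cup S_-$. The new arc meets
$e_+$ exactly in those $v_j^+$ with $t_j^+>t_i^-$. Treating the second half of
$\Gamma$ in the same way, we get
\begin{equation*}
  \deg\Gamma=\eta_-\sum_{t_i^-<t_j^+}\epsilon_i^-\epsilon_j^+
  \;+\;\eta_+\sum_{t_j^+<t_i^-}\epsilon_i^-\epsilon_j^+
\end{equation*}
with universal signs $\eta_\pm$.

Exchanging the roles of $F_-$ and $F_+$ reverses the interval $[-1,1]$. It also
reverses the orientation of the fiber product $Z$, because both factors have
codimension one in $W$. The orientation of $Z\times[-1,1]$ is thus symmetric in
the two factors, and $\eta_-=\eta_+$. We conclude that $\deg\Gamma=\pm d_-d_+$.

The two computations contradict the assumption $d_-d_+\ne0$. This proves
\eqref{eq:quadratic} and the theorem.
\end{proof}

\section{Examples and applications}

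We first give a restriction on the open books that can be Legendrian. After that
we describe situations in which the theorems produce closed orbits while the
criteria of \cite{NR,GNW,GZ} do not apply.

\begin{example}
The unit cotangent bundle of the flat torus $\T^{n+1}$ is hypertight, and every
compact subset of the standard $\R^{2n+1}$ embeds in any of its Darboux charts.
So Theorem~\ref{thm:lob} constrains the monodromy of every Legendrian open book
in $\R^{2n+1}$. For instance, a Legendrian open book on a $3$--sphere in $\R^5$
has disks as pages, and its binding is the unknot.

Read the other way, suppose that a closed contact $5$--manifold contains a
$3$--sphere with a Legendrian open book whose binding is any other fibered link.
Then every contact form has a contractible closed Reeb orbit, even if the sphere
is null-homotopic.
\end{example}

For belt spheres, the order can often be read off from the cohomology ring before
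the surgery.

\begin{lemma}\label{lem:decomposable}
Let $(M,\xi)$ be obtained from a closed connected contact manifold $M_0$ by a
surgery of index $k$, $2\le k\le n$, along a sphere $A$. Suppose that the rational
Poincaré dual of $A$ is a sum of products $a\cup b$ of classes of positive degree
that vanish on $A$. Then the belt sphere has infinite order in
$\pi_{2n+1-k}(M)$, and every contact form for $\xi$ has a contractible closed
Reeb orbit.
\end{lemma}

\begin{proof}
Put $l=2n+2-k$. The trace $T$ of the surgery is homotopy equivalent to
$M_0\cup_A\D^k$. Let $\eta\in H^l(T;\Q)$ be dual to the core disk; it restricts
to the Poincaré dual of $A$. Classes that vanish on $A$ extend over $T$, and
$H^l(T;\Q)\to H^l(M_0;\Q)$ is injective since $l>k$. So $\eta$ is a sum of
products, and it vanishes on every sphere.

If the belt sphere had finite order $r$, then $r$ copies of the cocore and a
null-homotopy in $M$ would form a sphere on which $\eta$ takes the value $\pm r$.
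Hence the order is infinite, and Theorem~\ref{thm:belt}.(i) applies.
\end{proof}

\begin{example}\label{ex:whitehead}
Let $n\ge4$ be even, and let $M_0\cong\S^{n-1}\times\S^2\times\S^n$ be the unit
cotangent bundle of the parallelizable manifold $\S^{n-1}\times\S^2$. A fixed
unit covector at a point $p\in\S^2$ lifts $\S^{n-1}\times\{p\}$ to an isotropic
sphere $A$. It has trivial normal bundle inside the Legendrian unit conormal
bundle $\S^{n-1}\times\S^1$, so we can perform a surgery of index $n$ along it.
The result $M$ is simply connected, and its belt sphere $N\cong\S^{n+1}$ is a
Legendrian open book.

The part of $M_0$ lying over a factor $\S^2$ is a closed oriented submanifold
that meets $A$ transversely in one point. Removing a ball around this point
leaves a submanifold of $M$ bounded by a parallel copy of $N$. So $N$ is zero in
homology and in oriented bordism, and neither \cite{NR} nor \cite{GNW} draws a
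conclusion from it.

On the other hand, $H^{n+2}(M_0;\Q)$ is spanned by a product of classes of
degrees $2$ and $n$, and both vanish on $A$. By Lemma~\ref{lem:decomposable}, $N$
has infinite order in $\pi_{n+1}(M)$. Theorem~\ref{thm:lob}.(iii) thus proves the
Weinstein conjecture for every contact structure on $M$ that agrees with the
given one near $N$.
\end{example}

\begin{example}\label{ex:coprime}
Let $M_1$ and $M_2$ be the simply connected spin $5$--manifolds with second
homology $\Z_2\oplus\Z_2$ and $\Z_3\oplus\Z_3$. Both carry contact structures
\cite{Geiges}. Their connected sum is simply connected and has torsion in its
homology, and both summands are rational homology spheres. It is therefore
excluded from the results on connected sums in \cite{GZ} and \cite{GNW}.

In fact the belt sphere is null-homotopic; compare \cite{Ruberman}. By Serre's
theorem, the homotopy groups of the two punctured summands are finite $2$--groups
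and finite $3$--groups respectively, and the class of the belt sphere comes from
both sides. Nevertheless, Theorem~\ref{thm:belt}.(ii) shows that for any contact
structures $\xi_1$ and $\xi_2$, every contact form on
$(M_1,\xi_1)\mathbin{\#}(M_2,\xi_2)$ has a contractible closed Reeb orbit.
\end{example}

\end{document}
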